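\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\va}{{\vec\alpha}}
\newcommand{\vv}{\mathsf v}
\DeclareMathOperator{\tr}{tr}

\title{A threefold way for the critical 2d stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical scaling limits of linear systems of stochastic heat equations in two dimensions, driven by mollified matrix-valued Gaussian noise. No positivity or commutativity is assumed. The limits are in bijection with completely positive semigroups on matrices, and the critical $2d$ stochastic heat flow is the scalar case. For an irreducible system the limit remembers only a division algebra ($\R$, $\mathbb C$ or $\mathbb H$), a probability vector and the fine-tuning constant. This gives infinitely many new non-Gaussian scaling-critical flows, often with far more symmetry than the equation. Their small-scale averages are described by Brownian motion on the general linear group. Except in the scalar case, they are not measures of finite mean variation.
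\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}
The stochastic heat equation with multiplicative white noise is scaling-critical in dimension two. When the noise is mollified and its strength is tuned to a logarithmic critical window, the solution converges to a random measure, the \emph{critical $2d$ stochastic heat flow} (SHF). Its moments were computed in \cite{BC98,CSZ19,GQT}. Caravenna, Sun and Zygouras \cite{CSZ23} constructed it from directed polymers, and Tsai \cite{Tsa24} characterized it and derived it from the mollified equation.

Drillick, Hou and Parekh \cite{DHP} recently obtained the same limit for a wide class of linear stochastic flows, including random walks in random environments; see also \cite{Sur26}. Two questions motivate their work. What determines whether a model belongs to this universality class? And which scaling-critical equations have a limit that is neither zero nor Gaussian?

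In all of these works the flow is scalar and nonnegative. Many natural linear flows are neither. Polymers with complex weights \cite{CD90,DES93} and polymers that carry a spin \cite{MK92} are standard examples. Below the critical point, vector-valued equations were studied by Dunlap and Graham \cite{DG23}. At the critical point, the only results for systems that we know of concern couplings of scalar flows \cite{GT25,CD25}.

We answer both questions for linear systems of mollified stochastic heat equations. The SHF turns out to be one member of a large family of critical flows. We construct this family, classify it, and give a necessary and sufficient condition for convergence to each member.

\subsection{Systems of stochastic heat equations}
Let $V=\R^n$. Fix an even $\varphi\in C_c^\infty(\R^2)$ with $\varphi\ge0$ and $\int\varphi=1$. Put $J=\varphi*\varphi$ and $J_\e=\e^{-2}J(\cdot/\e)$. Let $\xi^\e_a$ be independent centered Gaussian noises with covariance $\delta(t-s)J_\e(x-y)$. Given finitely many real $n\times n$ matrices $T_a^\e$, consider the It\^o system
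\begin{equation}\label{she}
\partial_t\mathbf u=\tfrac12\Delta\mathbf u+\beta\sum_aT^\e_a\mathbf u\,\xi^\e_a,\qquad \mathbf u(t,x)\in V,\quad x\in\R^2,
\end{equation}
where, with $\gamma_E$ the Euler constant,
\[
\beta^2=\frac{4\pi}{\ell},\qquad \ell=\log\e^{-2}+\log4-2\gamma_E-2\iint J(x)\log|x-y|\,J(y)\,dx\,dy .
\]
Complex equations are included by taking real coordinates. Write $Z^\e_{s,t}f$ for the solution at time $t$ that equals $f\in L^2(\R^2;V)$ at time $s$. The law of $Z^\e$ depends on the matrices only through
\[
M_\e=\sum_aT_a^\e\otimes T_a^\e\in\operatorname{End}(V\otimes V).
\]
We identify $V\otimes V$ with the $n\times n$ matrices, so that $T\otimes T$ acts by $X\mapsto TXT^\top$.

\begin{defn}
Let $\mathcal C$ be the set of finite sums $\sum_aT_a\otimes T_a$, that is, the real completely positive maps. It is a closed convex cone that contains the identity and is closed under products. A \emph{completely positive semigroup} is a family $\Phi_s=\Pi e^{s\Theta}$, $s>0$, where $\Pi^2=\Pi$, $\Theta=\Pi\Theta\Pi$, and $\Phi_s\in\mathcal C$ for all $s$.
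\end{defn}

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and let $P_t$ be the heat semigroup. For such a $\Phi$ put
\[
G_\Phi(v)=\int_0^\infty\frac{v^{s-1}}{\Gamma(s)}\Phi_s\,ds .
\]
In the coordinates $\bar x=(x_1+x_2)/2$ and $x=x_1-x_2$, let $Q^\Phi(t)$ be the operator on $L^2(\R^4;V\otimes V)$ with kernel
\begin{equation}\label{Qphi}
g_{t/2}(\bar y-\bar x)\Big[g_{2t}(y-x)I+4\pi\int_{u+v+u'=t}g_{2u}(y)\,G_\Phi(v)\,g_{2u'}(x)\,du\,dv\Big].
\end{equation}

\subsection{Results for general systems}
Throughout, $\e$ tends to zero along an arbitrary sequence.

\begin{ass}\label{ass}
There is $A\ge1$ such that $\|M_\e^k\|\le Ae^{Ak/\ell}$ for all $k\ge1$ and all $\e$.
\end{ass}

In the scalar case this says that the coupling is not above the critical window. Section \ref{s:red} shows that any fixed family whose $M$ has spectral radius one satisfies it, after its components are rescaled.

\begin{thm}[Main result---general systems]\label{main}
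To each completely positive semigroup $\Phi$ there corresponds a process
\[
\big(\langle\psi,Z^\Phi_{s,t}f\rangle:\ 0\le s<t,\ f,\psi\in L^2(\R^2;V)\big)
\]
with the following properties.
\begin{enumerate}
\item Under Assumption \ref{ass}, $Z^\e$ converges in finite-dimensional distributions if and only if
\begin{equation}\label{tune}
R(\mu)=\lim_{\e\to0}\big(\mu+\ell(I-M_\e)\big)^{-1}\quad\text{exists for all }\mu>A.
\end{equation}
In that case $R(\mu)=\Pi(\mu-\Theta)^{-1}$ for a completely positive semigroup $\Phi_s=\Pi e^{s\Theta}$, and the limit is $Z^\Phi$. It depends on $J$ and the $T^\e_a$ only through $\Phi$.
\item Every $\Phi$ arises in this way, and different semigroups give different laws.
\item $Z^\Phi$ is independent over disjoint time intervals, with $\E Z^\Phi_{s,t}=P_{t-s}$ and $\E(Z^\Phi_{s,t})^{\otimes2}=Q^\Phi(t-s)$. For $r<s<t$ and any orthonormal basis $(e_i)$ of $L^2(\R^2;V)$,
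\[
\langle\psi,Z^\Phi_{r,t}f\rangle=\sum_i\langle\psi,Z^\Phi_{s,t}e_i\rangle\langle e_i,Z^\Phi_{r,s}f\rangle\quad\text{in }L^2(\mathbb P).
\]
\end{enumerate}
\end{thm}

Condition \eqref{tune} takes the place of the critical tuning of a single eigenvalue in \cite{DHP}. For $n=1$ and $\Phi_s=e^{\theta s}$, the flow $Z^\Phi$ is the SHF by \cite[Proposition 1.5]{Tsa24}. Its parameter in \cite{DHP} is $\vartheta=\theta+\gamma_E$.

\subsection{Results for irreducible systems}
A family $(T_a)$ is \emph{irreducible} if it is not zero and has no common invariant subspace besides $0$ and $V$. Its commutant $\K$ is then isomorphic to $\R$, $\mathbb C$ or $\mathbb H$, by the theorems of Schur and Frobenius. This is the trichotomy behind Dyson's threefold way \cite{Dys62}.

\begin{thm}[Main result---the threefold way]\label{three}
Let $(T_a)$ be irreducible. After multiplying it by a constant and changing coordinates in $V$, we have
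\begin{equation}\label{gauge}
\sum_aT_aT_a^\top=I,\qquad \sum_aT_a^\top\rho\,T_a=\rho
\end{equation}
for a unique positive definite $\rho$ of trace one, and $\rho$ commutes with $\K$. Let $\theta\in\R$ and $T^\e_a=(1+\theta/\ell)^{1/2}T_a$.
\begin{enumerate}
\item $Z^\e$ converges to $Z^\Phi$, where $\Phi_s=e^{\theta s}\Pi$ and
\begin{equation}\label{Pi}
\Pi(X)=\sum_e\tr(e^\top\rho X)\,e .
\end{equation}
The sum is over the standard basis $\{1\}$, $\{1,i\}$ or $\{1,i,j,k\}$ of $\K$.
\item Two such limits have the same law, up to a linear change of coordinates, if and only if they have the same $\K$, the same eigenvalues of $\rho$ with multiplicities, and the same $\theta$.
\item Every triple $(\K,\rho,\theta)$ occurs. It is realized by the noise $\mathsf G\rho^{1/2}$, where $\mathsf G$ is a Ginibre matrix over $\K$.
\end{enumerate}
\end{thm}

Thus all other algebraic structure of the $T_a$ is lost in the limit. The last theorem describes the new flows on small scales. Let
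\[
Y_{s,t}(r)=\iint Z^\Phi_{s,t}(y,x)\,g_r(x)\,dx\,dy
\]
be the matrix obtained by starting from $g_r$ and integrating the solution. It is defined as an $L^2(\mathbb P)$ limit in Section \ref{s:small}. Let $W$ be the matrix Brownian motion with $\E[W_1\otimes W_1]=\Pi$, and let $\mathcal B$ solve $d\mathcal B=dW\,\mathcal B$ with $\mathcal B_0=I$.

\begin{thm}[Small scales]\label{small}
Fix $\sigma>0$ and let $r,t\to0$ with $\log(1/t)=e^{-\sigma}\log(1/r)$. For any $\Phi$, the matrix $Y_{0,t}(r)$ converges in law to $\mathcal B_\sigma$, with bounded second moments.
\end{thm}

\begin{cor}\label{cor}
Let $\Phi$ be as in Theorem \ref{three}, and fix $t>0$ and $\vv\in V\setminus\{0\}$. The field $Z^\Phi_{0,t}$ is not Gaussian. If $n\ge2$, then $\E|Y_{0,t}(r)\vv|\to\infty$ as $r\to0$. In particular, the initial-point marginal of $Z^\Phi_{0,t}$ is then not a random measure whose total variation has locally finite mean.
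\end{cor}

\subsection{Proof ideas and open questions}
In the moment expansion, two replicas that meet collide about $\ell$ times before another pair interacts. So $M_\e$ enters through its powers $M_\e^{s\ell}$, whose averaged limit is $\Phi_s$. This repeated blocking is formally the renormalization of matrix product states in \cite{V05}. The classification of its fixed points uses the Perron--Frobenius theory of \cite{EHK78,Fri78}, which we reprove over $\R$.

To pass from moments to laws, we exchange the flow one time slice at a time. This form of Lindeberg's method is due to Tsai \cite{Tsa24}, following the coarse-grained version in \cite{CSZ23}. Positivity is replaced by a scalar majorant for the matrix diagrams, and only second moments have to be matched. The nested time integrals that bound the majorant are of the kind used in \cite{CSZ19,LZ}. Theorem \ref{small} is a noncommutative version of the log-normal factorization across scales in \cite{CSZ17,DG22,GT26}.

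Our noise is Gaussian, with a single spatial profile, and all components have the same diffusivity. We do not treat matrix versions of the lattice models of \cite{DHP}. We also leave open convergence in path space, and whether the variation in Corollary \ref{cor} is infinite almost surely.

\medskip
\noindent\textbf{Outline.} Section \ref{s:2} finds the limit of the second moment and Section \ref{s:3} bounds the fourth. Section \ref{s:4} proves the main results. Section \ref{s:5} gives examples.

\medskip
\noindent\textbf{Notation.} $\E$ is expectation over the noise, and $\mathbf E$ is expectation over auxiliary Brownian motions. The letter $\alpha$ denotes a pair $\{i<j\}$, and $x_\alpha=x_i-x_j$. Constants $C$ do not depend on $\e$, which is always small. Assumption \ref{ass} is in force throughout.

\section{The renewal structure and second moment}\label{s:2}

\subsection{The moment expansion}
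For fixed $\e$, the chaos series gives $Z^\e_{s,t}$ a kernel whose $L^p(\mathbb P)$ norms are at most a constant, depending on $\e$, $p$ and $t-s$, times $g_{t-s}(y-x)$. These kernels compose, and they are independent over disjoint intervals.

By It\^o's formula, $Q^\e_h(t)=\E(Z^\e_{0,t})^{\otimes h}$ is the semigroup generated by $\frac12\Delta+\beta^2\sum_\alpha J_\e(x_\alpha)M_\alpha$. Here $M_\alpha$ is $M_\e$ acting on the tensor factors in $\alpha$. Expanding in the potential gives
\begin{equation}\label{dyson}
Q^\e_h(t)=\sum_\va M_\va\,D_\va(t),\qquad M_\va=M_{\alpha_1}\cdots M_{\alpha_q}.
\end{equation}
The sum is over words $\va=(\alpha_1,\dots,\alpha_q)$, $q\ge0$, and
\[
D_\va(t)F(\x)=\beta^{2q}\int_{0<t_1<\dots<t_q<t}\mathbf E_\x\Big[F(B(t))\prod_{i=1}^qJ_\e(B_{\alpha_i}(t_i))\Big]dt_1\cdots dt_q
\]
for independent planar Brownian motions $B=(B_1,\dots,B_h)$. A word is \emph{covering} if every index $1,\dots,h$ occurs in it. By inclusion--exclusion, $\E(Z^\e_{0,t}-P_t)^{\otimes h}$ is the sum \eqref{dyson} restricted to covering words.

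\subsection{The limiting semigroups}
\begin{lem}\label{semi}
Every sequence $\e\to0$ has a subsequence along which \eqref{tune} holds. When it holds, $R(\mu)=\Pi(\mu-\Theta)^{-1}$ for a unique completely positive semigroup. Every such semigroup is obtained from some $M_\e\in\mathcal C$ satisfying Assumption \ref{ass}.
\end{lem}

\begin{proof}
For $\mu>A$ and small $\e$,
\begin{equation}\label{Re}
R_\e(\mu):=\big(\mu+\ell(I-M_\e)\big)^{-1}=\frac1{\ell+\mu}\sum_{k\ge0}(1+\mu/\ell)^{-k}M_\e^k .
\end{equation}
Hence $R_\e(\mu)\in\mathcal C$ and $\limsup\|R_\e(\mu)\|\le A/(\mu-A)$. Choose a subsequence with $R_\e(\mu_0)\to R_0$. The resolvent identity then gives
\[
R_\e(\mu)\to R(\mu)=R_0\big(I+(\mu-\mu_0)R_0\big)^{-1}\qquad\text{for all }\mu>A.
\]
Split $V\otimes V$ into the invariant subspaces on which $R_0$ is invertible and nilpotent. On the second, $R(\mu)$ is a polynomial in $\mu$ that tends to zero at infinity, so it vanishes. Let $\Pi$ project onto the first along the second, and put $\Theta=(\mu_0-R_0^{-1})\Pi$. Then $R(\mu)=\Pi(\mu-\Theta)^{-1}$, and
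\[
\Pi e^{s\Theta}=\lim_{m\to\infty}\big(\tfrac msR(\tfrac ms)\big)^m\in\mathcal C .
\]
Uniqueness holds because $R$ is the Laplace transform of $\Phi$.

Conversely, given $\Phi$, take $M_\e=\Phi_{1/\ell}$. Then $M_\e^k=\Phi_{k/\ell}$ and $\ell(I-M_\e)=\ell(I-\Pi)-\Theta+O(1/\ell)$.
\end{proof}

We record three consequences of the definition of $G_\Phi$. First, $\int_0^\infty e^{-\lambda v}G_\Phi(v)dv=R(\log\lambda)$ for large $\lambda$. Next, since $1/\Gamma(s)\le2s$ and $\Phi_s\to\Pi$ as $s\to0$, we have for small $v$ and $t$
\begin{equation}\label{Gbd}
\|G_\Phi(v)\|\le\frac C{v\log^2(1/v)},\qquad \int_0^tG_\Phi(v)\,dv=\int_0^\infty\frac{t^s\,\Phi_s}{\Gamma(s+1)}ds=\frac{\Pi+o(1)}{\log(1/t)} .
\end{equation}

\subsection{Convergence of the second moment}
\begin{prop}\label{second}
If \eqref{tune} holds, then $Q^\e_2(t)\to Q^\Phi(t)$ in operator norm for each $t>0$.
\end{prop}

\begin{proof}
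The center of mass evolves freely, so we work in the relative coordinate. Let $\nu_k(dv,dz,dz')$ be the image of the measure
\[
\beta^{2k}J_\e(z_1)\,dz_1\prod_{i=2}^kg_{2s_i}(z_i-z_{i-1})J_\e(z_i)\,ds_i\,dz_i
\]
under the map to $(\sum s_i,z_1,z_k)$. The term with $k\ge1$ collisions in \eqref{dyson} has kernel $M_\e^k\int H\,d\nu_k$, where
\[
H(v,z,z')=\int_0^{(t-v)_+}g_{2u}(\cdot-z)\otimes g_{2(t-v-u)}(\cdot-z')\,du .
\]
Since $\|g_{2u}\|_2=(8\pi u)^{-1/2}$, the function $H$ is bounded with values in $L^2(\R^4)$, and it is continuous off $\{v=t\}$.

The Laplace transform of $\nu_k$ in $v$ is $\hat\nu_k(\lambda)=\beta^2\langle1,\mathcal G^{k-1}1\rangle$. Here $\mathcal G$ is the self-adjoint operator on $L^2(J\,dx)$ with kernel
\[
\frac{\beta^2}{2\pi}K_0\big(\sqrt\lambda\,\e|x-x'|\big)=1+\frac{-\log\lambda+\Lambda(x,x')+o(1)}{\ell},
\]
and $\Lambda$ equals $-2\log|x-x'|$ plus a constant. The definition of $\ell$ makes $\langle1,\Lambda1\rangle=0$.

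So $\mathcal G$ is an $O(1/\ell)$ perturbation of the projection onto constants. Its top eigenvalue is $1-(\log\lambda+o(1))/\ell$, its top eigenvector tends to $1$, and the rest of its spectrum is $O(1/\ell)$. Comparing with \eqref{Re}, we get for large $\lambda$
\[
\sum_{k\ge1}M_\e^k\hat\nu_k(\lambda)\to4\pi R(\log\lambda),\qquad \sum_{k\ge1}Ae^{Ak/\ell}\hat\nu_k(\lambda)\to\frac{4\pi A}{\log\lambda-A}.
\]
The second limit is the transform of a measure without atoms.

Each entry of $\sum M_\e^k\nu_k$ is dominated in variation by $\sum Ae^{Ak/\ell}\nu_k$, and the variables $z,z'$ are $O(\e)$. Apply the continuity theorem for Laplace transforms to the dominating measure, and to its sum with each entry. It shows that $\sum M_\e^k\nu_k$ converges vaguely to $4\pi G_\Phi(v)\,dv\,\delta_0(dz)\delta_0(dz')$, with no variation accumulating at $v=t$. We may therefore integrate $H$. The resulting kernels converge in $L^2(\R^4)$, and so in Hilbert--Schmidt norm.
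\end{proof}

\section{Bounds on the higher moments}\label{s:3}

\subsection{A scalar majorant}
Split a word into maximal runs of equal pairs, called \emph{blocks}. If their lengths are $k_1,\dots,k_m$, then
\[
\|M_\va\|\le c_\va:=\prod_{i=1}^mAe^{Ak_i/\ell}.
\]
Let $\bar Q_h=\sum_\va c_\va D_\va$, and let $\bar W_h$ be the same sum over covering words. These scalar kernels are nonnegative. They are symmetric, because reversing a word preserves $c_\va$ and takes $D_\va$ to its adjoint. They dominate the kernels of $Q^\e_h(t)$ and $\E(Z^\e_{0,t}-P_t)^{\otimes h}$ respectively.

\begin{lem}\label{diag}
There are $K,C$, depending only on $A$ and $J$, such that the following holds. Let $h\in\{2,4\}$, $t>0$, $0<\gamma\le\frac12$ and $\gamma\log\lambda\ge K$, and let $\e$ be small depending on $\lambda$.
\begin{enumerate}
\item If the Brownian motions are given constant drifts $b_1,\dots,b_h$, then
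\[
\bar Q_h(t)1(\x)\le1+Ce^{\lambda t}\sum_\alpha\int_0^t(t/u)^\gamma(J_\e*g_{2u})(x_\alpha+ub_\alpha)\,du .
\]
\item For a probability density $\omega$ on $\R^2$, and with no drifts,
\[
\langle\omega^{\otimes h},\bar W_h(t)1\rangle\le Ce^{\lambda t}(\eta^{h/2}+\eta^h),\qquad \eta=\frac1{\log\lambda}\int_0^t(t/u)^\gamma\|\omega*g_u\|_\infty\,du .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix a word with $m$ blocks, and fix its collision times. Let $u_i$ be the time from the end of block $i-1$ to the start of block $i$, where block $0$ ends at time $0$. We bound the factors $J_\e$ one at a time, starting from the last.

\emph{Collisions inside a block.} A collision that follows another of the same pair after a time $s$ contributes at most
\[
\kappa(s)=\|J_\e*g_{2s}\|_\infty\le\min\big\{(4\pi s)^{-1},C\e^{-2}\big\}.
\]
These waiting times sum to at most $t$. So we may insert a factor $e^{-\lambda s}$ for each, at the total cost $e^{\lambda t}$. We have $\beta^2\int_0^\infty e^{-\lambda s}\kappa(s)ds\le1-(\log\lambda-C)/\ell$. Summing over the length of a block therefore gives, for $K$ large,
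\begin{equation}\label{block}
\sum_{k\ge1}Ae^{Ak/\ell}\beta^2\Big(1-\frac{\log\lambda-C}{\ell}\Big)^{k-1}\le\frac C{\log\lambda}.
\end{equation}

\emph{The first collision of block $i\ge2$.} Its pair contains an index $j$ that is not in block $i-1$. Condition on the other paths, and on $B_j$ up to the end of block $i-2$. This determines all earlier factors, and leaves $B_j$ a Gaussian increment of variance at least $u_{i-1}+u_i$. So the contribution is at most $1/(2\pi(u_{i-1}+u_i))$. With $\chi(u)=(t/u)^\gamma$ we have
\begin{equation}\label{schur}
\int_0^t\frac{\chi(u)}{2\pi(u+u')}\,du\le\frac{\chi(u')}{2\sin\pi\gamma}\le\frac{\chi(u')}\gamma .
\end{equation}

Insert $\chi(u_m)\ge1$ and integrate $u_m,\dots,u_2$ in turn. By \eqref{block} and \eqref{schur}, each block after the first costs at most $C/(\gamma\log\lambda)$. For $K$ large this is at most $1/12$. There are at most six pairs, so the sum over $m$ and over the pairs converges. The first collision contributes $(J_\e*g_{2u_1})(x_\alpha+u_1b_\alpha)$. This proves (1).

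In (2) the starting points are independent with density $\omega$. Call a block \emph{fresh} if it contains an index absent from all earlier blocks. The position of that particle is independent of the earlier factors and of its partner. So the first collision of a fresh block contributes at most $\|\omega*g_{u_i}\|_\infty$. Since $\chi\ge1$ on $(0,t)$, such a block costs $C\eta$ in the same recursion. A covering word has between $h/2$ and $h$ fresh blocks, including the first. Each other block costs at most $1/12$, and (2) follows.
\end{proof}

\subsection{Weighted bounds}
Set
\[
w(\x)=1+\sum_\alpha|x_\alpha|^{-1/15},\qquad \Psi(\x)=e^{-\sum_i|x_i|}\,w(\x).
\]
Note that $\Psi\in L^1\cap L^2(\R^{2h})$.

\begin{prop}\label{weights}
Let $h\in\{2,4\}$ and $T<\infty$. Uniformly over small $\e$, $t\le T$ and $\tau\le1$,
\begin{gather}
\bar Q_h(t)1\le Cw,\qquad \bar Q_h(t)\big[e^{-\sum|x_i|}\big]\le C\Psi,\label{w1}\\
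\langle\Psi,\bar W_h(\tau)\Psi\rangle\le C\tau^{9h/20}.\label{w2}
\end{gather}
\end{prop}

\begin{proof}
Use Lemma \ref{diag} with $\gamma=1/30$ and a fixed $\lambda$. If $|b_i|\le1$ and $u\le T$, then $g_{2u}(x+ub_\alpha)\le Cg_{4u}(x)$. Moreover
\[
\int_0^\infty u^{-\gamma}(J_\e*g_{4u})(x)\,du=C\big(J_\e*|\cdot|^{-2\gamma}\big)(x)\le C|x|^{-2\gamma}.
\]
So $\bar Q_h(t)1\le Cw$, also in the presence of such drifts. Now $e^{-|y|}\le e^{b\cdot y}$ whenever $|b|\le1$. Take $b_i=-x_i/|x_i|$ and apply the Cameron--Martin formula. This gives the second bound in \eqref{w1}.

Let $\omega$ be the probability density proportional to $e^{-2|x|}$. By symmetry of $\bar W_h$ and then H\"older's inequality,
\[
\langle\Psi,\bar W_h\Psi\rangle\le\langle\Psi^2,\bar W_h1\rangle\le C\langle\omega^{\otimes h},\bar W_h1\rangle^{9/10}\langle\omega^{\otimes h}w^{20},\bar W_h1\rangle^{1/10}.
\]
The last factor is bounded, since $\bar W_h1\le Cw$ and $\omega^{\otimes h}w^{21}$ is integrable. For the other, Lemma \ref{diag}(2) applies with $\eta\le C\tau$.
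\end{proof}

\section{Proofs of main results}\label{s:4}

\subsection{Proof of Theorem \ref{main}}
The main step is a comparison of two systems.

\begin{prop}\label{lind}
Let $Z$ and $Z'$ be two sequences of flows \eqref{she}, possibly with different matrices, mollifiers and scales $\e$. Suppose that both satisfy Assumption \ref{ass} and \eqref{tune}, with the same $R$. Fix $s_j<t_j$ and $f_j,\psi_j\in C_c(\R^2;V)$ for $j\le d$. Put $X=(\langle\psi_j,Z_{s_j,t_j}f_j\rangle)_{j\le d}$ and define $X'$ likewise. Then $\E\phi(X)-\E\phi(X')\to0$ for every $\phi\in C^3_b(\R^d)$.
\end{prop}

\begin{proof}
Take $Z$ and $Z'$ independent. Divide $[0,\max t_j]$ into $O(1/\tau)$ intervals of length at most $\tau$, so that all $s_j$ and $t_j$ are division points. Let $X^{(i)}$ be defined with $Z$ on the first $i$ intervals and $Z'$ on the rest.

Let $[r,r']$ be the $i$th interval. If $[r,r']\subset[s_j,t_j]$, put $F_j=Z_{s_j,r}f_j$, $G_j=(Z'_{r',t_j})^*\psi_j$ and
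\[
S_j=\langle G_j,(Z_{r,r'}-P_{r'-r})F_j\rangle,\qquad S'_j=\langle G_j,(Z'_{r,r'}-P_{r'-r})F_j\rangle .
\]
Otherwise put $S_j=S'_j=0$. Then $X^{(i)}=U+S$ and $X^{(i-1)}=U+S'$. Here $U$, the $F_j$ and the $G_j$ do not depend on the noise in $[r,r']$, and $S$ and $S'$ are conditionally centered.

By \eqref{w1}, $|\E F_j^{\otimes h}|+|\E G_j^{\otimes h}|\le C\Psi$ for $h=2,4$. Independence and \eqref{w2} give $\E S_j^h\le C\tau^{9h/20}$. Hence
\[
\E|S_j|^3\le(\E S_j^2\,\E S_j^4)^{1/2}\le C\tau^{27/20},
\]
and the same holds for $S'_j$. Let $\mathcal D=Q_2(r'-r)-Q'_2(r'-r)$ be the difference of the two second-moment operators. Taylor's formula yields
\[
|\E\phi(X^{(i)})-\E\phi(X^{(i-1)})|\le C\sum_{j,k}\E\big|\langle G_j\otimes G_k,\mathcal D(F_j\otimes F_k)\rangle\big|+C\tau^{27/20}.
\]

The $F$'s are independent of the $G$'s. So the second moment of each bracket is at most
\[
\|\mathcal D\|^2\,\big\|\E(G_j\otimes G_k)^{\otimes2}\big\|_2\,\big\|\E(F_j\otimes F_k)^{\otimes2}\big\|_2 .
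\]
With $(\tilde F_j,\tilde F_k)$ an independent copy of $(F_j,F_k)$,
\[
\big\|\E(F_j\otimes F_k)^{\otimes2}\big\|_2^2=\E\big[\langle F_j,\tilde F_j\rangle^2\langle F_k,\tilde F_k\rangle^2\big]\le\|\E F_j^{\otimes4}\|_2\,\|\E F_k^{\otimes4}\|_2\le C .
\]
The same bound holds for the $G$'s. By Proposition \ref{second}, $\|\mathcal D\|\to0$ for fixed $\tau$. Summing over $i$ gives $\limsup|\E\phi(X)-\E\phi(X')|\le C\tau^{7/20}$. Now let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{tune}. By Proposition \ref{second}, $\E\langle\psi,Z^\e_{s,t}f\rangle^2\le C\|\psi\|_2^2\|f\|_2^2$. So the finite-dimensional distributions are tight, and it suffices to treat test functions in $C_c$. By Proposition \ref{lind}, any two subsequential limits agree, even if they come from different systems with the same $R$. By Lemma \ref{semi}, this defines $Z^\Phi$ for every $\Phi$ and proves convergence to it.

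Independence passes to the limit. So do the first two moments, since fourth moments are bounded by \eqref{w1}. Let $\pi_k$ be the projection onto the span of $e_1,\dots,e_k$. For $\e>0$, the error of the $k$th partial sum in (3) has second moment
\[
\big\langle Q_2^\e(t-s)^*\psi^{\otimes2},\,(I-\pi_k)^{\otimes2}Q^\e_2(s-r)f^{\otimes2}\big\rangle .
\]
This tends to zero as $\e\to0$ and then $k\to\infty$. Fatou's lemma gives (3).

The law of $Z^\Phi$ determines $Q^\Phi(t)$ for all $t$. A Laplace transform of \eqref{Qphi} in $t$ then determines $R$, and hence $\Phi$. This proves (2). Finally, suppose $Z^\e$ converges in law. By (2), all subsequential limits in Lemma \ref{semi} coincide, so \eqref{tune} holds.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
Write $M(X)=\sum_aT_aXT_a^\top$.

\smallskip\noindent\textbf{Step 1. Normalization.}
Apply Brouwer's theorem to $X\mapsto(X+MX)/\tr(X+MX)$ on the positive semidefinite matrices of trace one. It gives $X_0\ge0$ with $MX_0=cX_0$. Since $T_aX_0T_a^\top\le cX_0$, the range of any such eigenvector is invariant. So $X_0$ is positive definite and $c>0$. Rescaling and replacing $T_a$ by $X_0^{-1/2}T_aX_0^{1/2}$ gives $\sum T_aT_a^\top=I$.

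The transposed family is also irreducible, so $M^*$ has a positive definite eigenvector $\rho$ of trace one. Pairing with $I$ shows that its eigenvalue is $1$. If $\rho'$ is another, then $\rho'-c'\rho$ is singular and positive semidefinite for a suitable $c'$. It is therefore zero, and $\rho$ is unique.

\smallskip\noindent\textbf{Step 2. Fixed points.}
If $X\in\K$ then $MX=X$. Conversely, if $MX=X$, then also $MX^\top=X^\top$, and expanding gives
\[
\sum_a(XT_a-T_aX)(XT_a-T_aX)^\top=M(XX^\top)-XX^\top .
\]
The right side has zero pairing with $\rho$, so $X\in\K$. Thus $\K$ is the fixed space of $M$, and it is closed under transposition.

A symmetric element of $\K$ is a scalar, since its eigenspaces are invariant. It follows that transposition is the usual conjugation of $\K$, and the units $e$ are orthogonal matrices. The matrix $e^\top\rho e$ is positive, of trace one and fixed by $M^*$. So it equals $\rho$, and $\rho$ commutes with $\K$. The matrices $\rho e$ are fixed by $M^*$ and satisfy $\tr(e^\top\rho e')=\delta_{ee'}$.

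\smallskip\noindent\textbf{Step 3. Convergence.}
The row $\mathbf T=(T_a)_a$ satisfies $\mathbf T\mathbf T^\top=I$, and $MX=\mathbf T(X\oplus\dots\oplus X)\mathbf T^\top$. So $M$ is a contraction for the operator norm on matrices. Hence $M_\e=(1+\theta/\ell)M$ satisfies Assumption \ref{ass}, and the eigenvalue $1$ of $M$ is semisimple. By Step 2 its spectral projection is \eqref{Pi}. Therefore
\[
R_\e(\mu)=\big(\mu-\theta M+\ell(I-M)\big)^{-1}\to\frac{\Pi}{\mu-\theta},
\]
and Theorem \ref{main} gives (1).

\smallskip\noindent\textbf{Step 4. Classification.}
A change of coordinates $L$ conjugates $\Phi$ by $L\otimes L$. Suppose two systems have the same data. Choosing orthonormal $\K$-bases of the eigenspaces of $\rho$ gives an orthogonal $L$ that intertwines both $\K$ and $\rho$, and hence $\Pi$.

Conversely, $\Phi$ determines $\theta$ and $\dim\K=\operatorname{rank}\Pi$. The symmetric matrices in the ranges of $\Pi$ and $\Pi^*$ are the multiples of $I$ and of $\rho$. Under $L$ these become $LL^\top$ and $L^{-\top}\rho L^{-1}$. Their product, normalized to have trace one, is conjugate to $\rho$. With Theorem \ref{main}(2), this proves (2).

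For (3), let $V=\K^m$, and let $(\mathsf G_a)$ be an orthonormal basis of the algebra $\mathcal A$ of matrices commuting with $\K$. Put $T_a=c\,\mathsf G_a\rho^{1/2}$. These matrices span $\mathcal A$, so they are irreducible with commutant $\K$. The sums $\sum\mathsf G_a\rho\,\mathsf G_a^\top$ and $\sum\mathsf G_a^\top\rho\,\mathsf G_a$ do not depend on the basis. They therefore commute with the orthogonal elements of $\mathcal A$, which act transitively on the unit sphere, and so they are scalars. This gives \eqref{gauge} for a suitable $c$. \qed

\subsection{Proofs of Theorem \ref{small} and Corollary \ref{cor}}\label{s:small}
Let $Y^\e_{s,t}(r)=\int Z^\e_{s,t}g_r$. By \eqref{w1}, the part of this integral outside a large ball is small in $L^2(\mathbb P)$, uniformly in $\e$. So $Y_{s,t}(r)$ is well defined, and the $Y^\e$ converge to the $Y$ jointly in law. By Proposition \ref{second} and the majorants \eqref{w1}, all second moments below converge to the values computed from \eqref{Qphi}.

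Let $m$ be a bounded continuous complex function, and let $F=Z^\e_{0,t}g_r$. Then \eqref{Qphi} gives
\begin{equation}\label{cov}
\lim_{\e\to0}\E\Big[\int mF\otimes\overline{\int mF}\Big]=\Big|\int mg_{r+t}\Big|^2I+\int_{u+v+u'=t}\frac{G_\Phi(v)}{r+u'}\,\mathbf E|P_um(N)|^2\,du\,dv .
\end{equation}
Here $N$ is a centered Gaussian point with covariance $\frac12(r+u'+v)I$. In particular,
\begin{equation}\label{covY}
\E\big[Y_{0,t}(r)^{\otimes2}\big]=I+\int_0^tG_\Phi(v)\log\frac{r+t-v}r\,dv .
\end{equation}

\begin{lem}[Factorization]\label{fact}
If $0<r\le t_1<t_2$ and $t_1$ is small, then
\[
\E\big|Y_{0,t_2}(r)-Y_{t_1,t_2}(t_1)\,Y_{0,t_1}(r)\big|^2\le C\,\frac{\log(1/r)}{\log(1/t_1)}\int_0^{t_2}\|G_\Phi(v)\|\,dv .
\]
\end{lem}

\begin{proof}
For $\e>0$ the difference is $\int Z^\e_{t_1,t_2}\tilde F$, where $F=Z^\e_{0,t_1}g_r$ and $\tilde F=F-g_{t_1}\int F$. Since $\int\tilde F=0$, its second moment converges to
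\[
\iint k(x_1-x_2)\lim_{\e\to0}\E[\tilde F(x_1)\otimes\tilde F(x_2)]\,dx_1dx_2,\qquad k=4\pi\int_{u+v\le t_2-t_1}G_\Phi(v)\,g_{2u}\,du\,dv .
\]
We evaluate this in Fourier space, where $\|\hat k(p)\|\le4\pi|p|^{-2}\int_0^{t_2}\|G_\Phi\|$.

The Fourier transform of $\tilde F$ is $\int m_pF$, with $m_p(x)=e^{-ip\cdot x}-e^{-t_1|p|^2/2}$. Put $q_p(u)=\min\{t_1|p|^2,e^{-u|p|^2}\}$. Considering $t_1|p|^2\le1$ and $t_1|p|^2>1$ separately, we find
\[
\Big|\int m_pg_{r+t_1}\Big|^2\le Cq_p(t_1),\qquad \mathbf E|P_um_p(N)|^2\le Cq_p(u).
\]
Also $\int q_p(u)|p|^{-2}dp\le C(1+\log(t_1/u))$. By \eqref{cov} and Fatou's lemma, it remains to bound
\[
1+\int_0^{t_1}\|G_\Phi(v)\|\int_0^{t_1-v}\frac{1+\log(t_1/u)}{r+t_1-v-u}\,du\,dv .
\]
Splitting the inner integral at its midpoint bounds it by $C\log(1/r)\big(1+\log\frac{t_1}{t_1-v}\big)$. By \eqref{Gbd}, the whole expression is at most $C\log(1/r)/\log(1/t_1)$.
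\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Fix a large $k$ and put $\delta=\sigma/k$. Define $t_0=r,\dots,t_k=t$ by $L_j:=\log(1/t_j)=e^{-j\delta}\log(1/r)$. Let $A_1=Y_{0,t_1}(r)$, and let $A_j=Y_{t_{j-1},t_j}(t_{j-1})$ for $j\ge2$. These matrices are independent with mean $I$.

By \eqref{covY} and \eqref{Gbd}, as $r\to0$,
\[
\E(A_j-I)^{\otimes2}=\frac{L_{j-1}-L_j}{L_j}\,\Pi+o(1)\to(e^\delta-1)\Pi .
\]
Apply Lemma \ref{diag}(2) with $\omega=g_{t_{j-1}}$, $\lambda=1/t_j$ and $\gamma=K/L_j$. Then
\[
\eta\le\frac C{L_j}\Big(\frac{t_j}{t_{j-1}}\Big)^\gamma\Big(1+\log\frac{t_j}{t_{j-1}}\Big)\le C\delta
\]
for small $r$. So $\E|A_j-I|^4\le C\delta^2$, by Fatou's lemma. By Lemma \ref{fact}, \eqref{Gbd} and induction on $j$, we have $Y_{0,t}(r)-A_k\cdots A_1\to0$ in $L^2$.

The multiplicative increments $\mathcal B_{j\delta}\mathcal B_{(j-1)\delta}^{-1}$ are independent with mean $I$. They have covariance $e^{\delta\Pi}-I=(e^\delta-1)\Pi$ and centered fourth moments $O(\delta^2)$. For both families the expected fourth tensor power is $I+O(\delta)$. So all products of at most $k$ factors have fourth moments bounded uniformly in $k$.

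Now exchange the factors one at a time. For $\phi\in C_b^3$, each exchange changes the expectation of $\phi$ by $O(\delta^{3/2})+o(1)$. The total error is $O(\delta^{1/2})+o(1)$. Let $r\to0$ and then $k\to\infty$. The second moments are bounded by \eqref{covY}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $|\vv|_\rho^2=\langle\vv,\rho\vv\rangle$, and let $\rho_0>0$ be the least eigenvalue of $\rho$. By \eqref{Pi}, $\Pi(\vv\vv^\top)=|\vv|^2_\rho I$. So $\vv_\sigma=\mathcal B_\sigma\vv$ is a martingale that never vanishes, with bracket $|\vv_\sigma|_\rho^2I\,d\sigma$. By It\^o's formula, the drifts of $|\vv_\sigma|$ and $|\vv_\sigma|_\rho$ are respectively
\[
\frac{(n-1)|\vv_\sigma|_\rho^2}{2|\vv_\sigma|}\qquad\text{and}\qquad\frac{|\vv_\sigma|_\rho}2\Big(1-\frac{|\rho\vv_\sigma|^2}{|\vv_\sigma|_\rho^2}\Big).
\]
Consequently
\begin{equation}\label{growth}
e^{(n-1)\rho_0\sigma/2}|\vv|\le\E|\mathcal B_\sigma\vv|\le Ce^{(1-\rho_0)\sigma/2}|\vv| .
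\end{equation}

Fix $\sigma$, and define $t_1$ by $\log(1/t_1)=e^{-\sigma}\log(1/r)$. For $\e>0$ the matrix $Y^\e_{0,s}(r)$ is a martingale in $s$. Jensen's inequality passes to the limit $\e\to0$, and Theorem \ref{small} gives
\[
\E|Y_{0,t}(r)\vv|\ge\E|Y_{0,t_1}(r)\vv|\to\E|\mathcal B_\sigma\vv|\qquad\text{as }r\to0 .
\]
If $n\ge2$, this limit is unbounded in $\sigma$ by \eqref{growth}, so $\E|Y_{0,t}(r)\vv|\to\infty$. For a stationary random measure of locally finite mean variation, these expectations would be bounded in $r$.

Finally, use Lemma \ref{fact} with $t_2=t$. By \eqref{covY}, $\E|Y_{t_1,t}(t_1)|^2\le C\log(1/t_1)$, and this matrix is independent of $Y_{0,t_1}(r)$. Hence
\[
\limsup_{r\to0}\frac{\E|Y_{0,t}(r)\vv|}{\sqrt{\log(1/r)}}\le Ce^{-\sigma/2}\,\E|\mathcal B_\sigma\vv|\le Ce^{-\rho_0\sigma/2}.
\]
As $\sigma$ is arbitrary, the left side is zero. But \eqref{covY} gives $\E|Y_{0,t}(r)\vv|^2\ge c\log(1/r)$. The $L^1$ and $L^2$ norms of Gaussian vectors are comparable, so $Z^\Phi_{0,t}$ is not Gaussian.
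\end{proof}

\section{Examples of models satisfying the hypotheses}\label{s:5}

\subsection{Complex temperature}
Take the scalar equation with real noise and coupling $e^{i\phi}(1+\theta/\ell)^{1/2}\beta$. In real coordinates, $T$ is the rotation by $\phi$. For $\phi\in\pi\mathbb Z$ the limit is the SHF. For every other $\phi$ the system is irreducible, with $\K=\mathbb C$ and $\rho=I/2$. So all non-real phases lead to one complex flow. It is also the limit of the equation driven by circularly symmetric complex noise.

\subsection{Polymers carrying a spin}
Let $V$ be a nontrivial irreducible real representation of a compact connected simple Lie group. Let $(T_a)$ be the image of an orthonormal basis of its Lie algebra. The $T_a$ are antisymmetric and the Casimir operator is scalar, so $\rho=I/n$. The limit therefore depends only on $\theta$, on $n$, and on whether the representation is real, complex or quaternionic.

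For example, $SU(2)$ on $\mathbb C^2$ gives the quaternionic flow, and $SU(m)$ on $\mathbb C^m$ with $m\ge3$ gives a complex one. The seven-dimensional representations of $SO(3)$, $G_2$ and $SO(7)$ all give the same limit. Its law is invariant under conjugation by the whole of $O(7)$.

\subsection{Coupled scalar equations}
If the $T^\e_a$ are diagonal, then \eqref{she} consists of $n$ scalar equations whose noises have some covariance matrix $(c^\e_{ij})$. Suppose that $\ell(c^\e_{ij}-1)\to\theta_{ij}\in[-\infty,\infty)$, with each $\theta_{ii}$ finite. Then Theorem \ref{main} applies, and $\Phi_s$ multiplies the $(i,j)$ entry by $e^{s\theta_{ij}}$. The limit is a coupling of $n$ copies of the SHF, with parameters $\theta_{ii}$. Flows $i$ and $j$ are independent when $\theta_{ij}=-\infty$, since independent noises give the same $\Phi$ for that pair. Couplings of this kind, and this independence, appear in \cite{GT25,CD25}.

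\subsection{Reducible systems}\label{s:red}
Let $(T_a)$ be any fixed family for which $M$ has spectral radius one. Put it in block upper triangular form, with diagonal blocks that are irreducible or zero. By Step 1 in the proof of Theorem \ref{three}, we may arrange that $\sum T_aT_a^\top\le I$ within each diagonal block.

Now multiply the $j$th block of components by $\ell^j$. This multiplies the $(i,j)$ block of $T_a$ by $\ell^{i-j}$. So $M_\e=M_0+M_1/\ell+O(\ell^{-2})$, where $M_0$ is a contraction for the operator norm on matrices. Assumption \ref{ass} follows. Condition \eqref{tune} holds with $\Pi$ the spectral projection of $M_0$ at $1$, and $\Theta=\Pi M_1\Pi$. Hence the rescaled system converges to $Z^\Phi$.

\end{document}
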